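\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}

\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\car}{char}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Fil}{\mathcal{F}}
\newcommand{\sep}{{\mathrm{sep}}}

\begin{document}

\title[Essential dimension of symmetric groups]{Essential dimension of symmetric groups, via Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the essential dimension of the symmetric group $S_n$ over a field of characteristic $p > 0$ is at most $n - 2 - \lfloor \log_{2p} n \rfloor$ for all $n \ge 5$. It was known to be at most $n-3$, and at most $n-4$ for infinitely many $n$. In particular, $n - \ed(S_n)$ tends to infinity, and the value $n-3$ that is expected in characteristic zero occurs for only finitely many $n$. The proof compresses the permutation representation into a projective variety of large codimension, whose equations come from lifting the normalizer of a maximal torus of $\GL_n$ to Witt vectors. We also obtain a normal form for \'etale algebras in characteristic $p$.
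\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The essential dimension $\ed_k(S_n)$ of the symmetric group over a field $k$ is the least number of algebraically independent parameters that remain in the general polynomial
\[
f = t^n + a_1 t^{n-1} + \cdots + a_n
\]
after a Tschirnhaus transformation. (The transformation must be defined over the field $k(a_1, \ldots, a_n)$; no auxiliary equations may be solved.) The problem of finding this number goes back to Klein. For $n \ge 5$, fractional linear transformations remove three parameters, so $\ed_k(S_n) \le n-3$ over every field. From below, $\ed_k(S_n) \ge \lfloor n/2 \rfloor$ if $\car k \ne 2$, and $\ed_k(S_n) \ge \lfloor n/3 \rfloor$ if $\car k = 2$, see \cite{BR} and \cite[\S4]{RSh}. In characteristic zero the upper bound is attained for $n = 5, 6, 7$ \cite{BR}, \cite{Duncan}, and it is widely believed to be attained for all $n \ge 5$, see \cite[\S1]{ER}. (The surveys \cite{M:ed} and \cite{Rei:ICM} give more background.)

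To our knowledge, the only improvement on the upper bound is due to Edens and Reichstein \cite{ER}, who showed that in each prime characteristic $\ed_k(S_n) \le n-4$ for infinitely many $n$. This left open whether $n-3$ is nonetheless the correct value for infinitely many other $n$, and whether $n - \ed_k(S_n)$ is bounded. In this paper we show that the answer to both questions is no, in every prime characteristic.

\begin{thm} \label{main}
Let $k$ be a field of characteristic $p > 0$. Then, for every $n \ge 5$,
\[
\ed_k(S_n) \le n - 2 - \lfloor \log_{2p} n \rfloor.
\]
\end{thm}

The excluded case $n = 4$ is a true exception when $p = 2$ (Example \ref{S4}). Essential dimension does not increase on passing to a subgroup \cite[Th.~6.19]{BF}, so the same bound holds for the alternating group. For the same reason the sequence $\ed_k(S_n)$ is nondecreasing, and the theorem implies that $\ed_k(S_{n+1}) = \ed_k(S_n)$ for infinitely many $n$.

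\subsection*{Small degrees}
Theorem \ref{main} is a consequence of a more precise statement. For $r \ge 2$, put
\begin{equation} \label{nr}
n_r := 2 + p \cdot \frac{(2p)^{r-1} - 1}{2p-1}.
\end{equation}

\begin{thm} \label{precise}
Let $k$ be a field of characteristic $p > 0$. If $r \ge 2$ and $n \ge \max \{ n_r, 5 \}$, then
\[
\ed_k(S_n) \le n - r - 1.
\]
\end{thm}

For $r = 2$ we have $n_2 = p+2$ and recover the classical bound. For $r = 3$, the theorem says that $\ed_k(S_n) \le n-4$ for \emph{every} $n \ge 2p^2 + p + 2$. The table lists the value of $n$ from which the theorem gives each of the first few bounds.
\[
\begin{array}{c|rrr}
 & n-4 & n-5 & n-6 \\ \hline
p = 2 & 12 & 44 & 172 \\
p = 3 & 23 & 131 & 779 \\
p = 5 & 57 & 557 & 5557
\end{array}
\]
For comparison, when $p$ is odd the bound $n-4$ is proved in \cite{ER} for those multiples $n$ of $p$ that have at least five nonzero binary digits (four suffice if $k \supseteq \F_{p^2}$). The condition on the digits arises from an application of Springer's theorem to the quadric $\Tr(x) = \Tr(x^2) = 0$. Finitely many of those values of $n$ may be smaller than $n_3$, and these are not covered by Theorem \ref{precise}.

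\subsection*{Removing coefficients}
Let $E$ be an \'etale algebra of degree $n$ over a field $K$. For $x \in E$, there are unique elements $z_m(x) \in K$ such that
\[
\det(1 - xX) = \prod_{m \ge 1} \left(1 - z_m(x) X^m\right) \quad \text{in $K[[X]]$},
\]
where $x$ acts on $E$ by multiplication. Knowing $z_1(x), \ldots, z_n(x)$ is the same as knowing the characteristic polynomial of $x$. Our Tschirnhaus transformation makes $r$ of these coordinates vanish.

\begin{thm} \label{normal}
Let $K$ be an infinite field of characteristic $p > 0$. If $r \ge 2$ and $n \ge \max \{ n_r, 5 \}$, then every \'etale $K$-algebra of degree $n$ has a generator $x$ such that
\[
z_1(x) = z_p(x) = z_{p^2}(x) = \cdots = z_{p^{r-1}}(x) = 0.
\]
\end{thm}

For example, in characteristic 2 and for $n \ge 12$, one can remove the coefficients of $t^{n-1}$, $t^{n-2}$, and $t^{n-4}$. In characteristic 3 and for $n \ge 5$, one can remove those of $t^{n-1}$ and $t^{n-3}$. For $n = 5$ this is a case of Hermite's theorem on the quintic, which holds in every characteristic \cite{Kraft}.

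\subsection*{Characteristic zero}
Our results do not settle the question in characteristic zero. They do limit one way of approaching it. The essential dimension of $S_n$ in characteristic zero is at least $\ed_{\overline{\F}_p}(S_n)$ for $n \ge 5$ \cite[Cor.~3.4(b)]{BRV}, and Theorem \ref{main} shows that this inequality, for a fixed $p$, cannot give a lower bound of the form $n - O(1)$.

If one allows auxiliary equations to be solved, the analogous invariant is the resolvent degree. Over $\mathbb{C}$, it is at most $n - 2 - \lfloor \sqrt{n-2} \rfloor$ \cite{RSc}. Upper bounds on resolvent degree do not give upper bounds on essential dimension.

\subsection*{The method}
Our setup resembles the approach of Garibaldi and Guralnick \cite{GG} to connected groups. They pass to the normalizer of a maximal torus, take a representation on which it acts by monomial matrices, and compress that representation to a generically free action on a projective variety. In \cite[Remark 6.10]{GG} they also exploit Frobenius twists to obtain a representation that exists only in characteristic $p$. Here we use the normalizer $N$ of the diagonal torus in $\GL_n$, whose component group is $S_n$. The Teichm\"uller map lifts the monomial action of $N$ to Witt vectors of length $r$, giving an iterated extension of $r$ Frobenius twists of the natural module. From it we obtain $r$ symmetric equations, of degrees $1, p, \ldots, p^{r-1}$.

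The main work is to solve these equations with no separable extension of the ground field. We do so one at a time, moving the solution by an element of the torus at each step. Making an equation tractable by first forcing its mixed terms to vanish is an old idea, used for example by Brauer \cite{Brauer}. What is special here is that both the mixed terms and the remaining equation can be handled by linear algebra (Lemma \ref{step}).

\section{Generically free actions}

Throughout, $k$ is a field of characteristic $p > 0$. For a finite group $G$ and a $G$-torsor over an extension $K$ of $k$, consider the least transcendence degree over $k$ of a subfield of $K$ to which the torsor descends. The maximum of these numbers, over all $K$ and all torsors, is $\ed_k(G)$. Torsors under $S_n$ correspond to \'etale algebras of degree $n$.

An action of $G$ on an irreducible variety is \emph{generically free} if it is free on a dense open subset. As $G$ is finite, this is the same as being faithful. We use the following standard description of essential dimension, which is valid over every field; see \cite[Prop.~4.11]{BF} or \cite[Props.~3.1, 3.11]{M:ed}, and compare \cite[Lemma 3.1]{GG}.

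\begin{lem} \label{compress}
Let $U$ be a faithful representation of $G$ over $k$. Then $\ed_k(G)$ is the least dimension of a generically free $G$-variety $Y$ for which there is a dominant $G$-equivariant rational map $U \dashrightarrow Y$. $\hfill\qed$
\end{lem}

\subsection*{The general polynomial}
Let $S_n$ permute independent indeterminates $u_1, \ldots, u_n$, write $\prod (t - u_i) = t^n + a_1 t^{n-1} + \cdots + a_n$, and put
\[
K_0 := k(a_1, \ldots, a_n) \quad \text{and} \quad E_0 := K_0(u_1).
\]
For $x \in E_0$, we write $x_i$ for the image of $x$ under the $K_0$-embedding $u_1 \mapsto u_i$. Then $\sigma(x_i) = x_{\sigma(i)}$ for all $\sigma \in S_n$.

\begin{lem} \label{free}
Suppose $n \ge 5$ and $x \in E_0 \setminus K_0$. Then $x_1, \ldots, x_n$ are distinct. If $Z \subseteq \P^{n-1}_k$ is defined by homogeneous polynomials that vanish at $(x_1, \ldots, x_n)$, then $\ed_k(S_n) \le \dim Z$.
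\end{lem}

\begin{proof}
If two of the $x_i$ were equal then all would be, because $S_n$ is 2-transitive, and $x$ would lie in $K_0$. Let $Y \subseteq Z$ be the closure of the image of the equivariant rational map $[x_1 : \cdots : x_n] \colon \Aff^n \dashrightarrow \P^{n-1}$. It is irreducible, and its function field is generated by the ratios $x_i/x_1$. The 3-cycle $(2\,3\,4)$ sends $x_2/x_1$ to $x_3/x_1 \ne x_2/x_1$. Thus the kernel of the action on $Y$ is a normal subgroup of $S_n$ that does not contain $A_n$, so it is trivial. Now apply Lemma \ref{compress}.
\end{proof}

\begin{eg} \label{S4}
For $n = 4$ and $p = 2$, the inequality in Theorem \ref{main} would read $\ed_k(S_4) \le 1$. By Lemma \ref{compress} and L\"uroth's theorem, $S_4$ would then embed in $\PGL_2(k)$. This is impossible, as the Sylow 2-subgroup of $S_4$ is not abelian, whereas in characteristic 2 every finite 2-subgroup of $\PGL_2(k)$ is abelian.
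\end{eg}

\section{Witt vectors}

We recall what we need about Witt vectors, referring to \cite[\S{II.6}]{Serre}. For a commutative ring $R$, the ring $W(R)$ consists of sequences $\alpha = (\alpha_0, \alpha_1, \ldots)$ in $R$. Its ring structure is functorial in $R$, and the ghost components $\sum_{j \le m} p^j \alpha_j^{p^{m-j}}$ are ring homomorphisms $W(R) \to R$. Keeping only the first $r$ components gives the quotient ring $W_r(R)$, and $W_1(R) = R$.

The \emph{Teichm\"uller map} $c \mapsto [c] := (c, 0, 0, \ldots)$ is multiplicative. The shift $V\alpha := (0, \alpha_0, \alpha_1, \ldots)$ is additive and induces an injection $W_r(R) \to W_{r+1}(R)$. We have
\begin{equation} \label{teich}
[c]\alpha = (c\alpha_0, c^p \alpha_1, c^{p^2} \alpha_2, \ldots), \quad \text{hence} \quad [c] \cdot V\alpha = V([c^p]\alpha).
\end{equation}
If $R$ is an $\F_p$-algebra, then
\begin{equation} \label{timesp}
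p\alpha = (0, \alpha_0^p, \alpha_1^p, \ldots).
\end{equation}

For an \'etale algebra $E$ of degree $n$ over a field $K$, define the \emph{trace}
\[
\Tr \colon W_r(E) \to W_r(K) \quad \text{via} \quad \Tr(\alpha) := \sum\nolimits_\sigma \sigma(\alpha),
\]
where $\sigma$ runs over the $n$ homomorphisms of $K$-algebras $E \to K_\sep$ and acts on each component. The sum is fixed by the Galois group of $K_\sep/K$, so its components do lie in $K$. The trace is $W_r(K)$-linear and commutes with $V$ and with truncation. For $r = 1$ it is the usual trace.

\subsection*{Witt vectors of bounded degree}
Write $P_d$ for the space of polynomials in $K[t]$ of degree at most $d$, and put
\[
\Fil_d := \{ \alpha \in W(K[t]) \mid \text{$\deg \alpha_j \le p^j d$ for all $j$} \}.
\]
This is a version of the filtration by order of pole that is familiar from the ramification theory of Artin--Schreier--Witt extensions \cite{Brylinski}.

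\begin{lem} \label{fil}
For all integers $d, e \ge 0$:
\begin{enumerate}
\item \label{fil.ring} $\Fil_d$ is an additive subgroup of $W(K[t])$, and $\Fil_d \Fil_e \subseteq \Fil_{d+e}$.
\item \label{fil.ker} The homomorphism $\Fil_d \to P_d$ given by $\alpha \mapsto \alpha_0$ is surjective, with kernel $V\Fil_{pd}$.
\end{enumerate}
\end{lem}

\begin{proof}
Give $\alpha_i$ and $\beta_i$ the weight $p^i$. The $j$-th components of $\alpha \pm \beta$ and $\alpha\beta$ are universal integer polynomials, determined recursively by the ghost components. The recursion shows that the $j$-th component of $\alpha \pm \beta$ is homogeneous of weight $p^j$, and that the $j$-th component of $\alpha\beta$ is homogeneous of weight $p^j$ in the $\alpha_i$ and also of weight $p^j$ in the $\beta_i$. This gives \eqref{fil.ring}.

For \eqref{fil.ker}, each $h \in P_d$ is the image of $[h] \in \Fil_d$. An element of $W(K[t])$ with $\alpha_0 = 0$ has the form $V\beta$, and it lies in $\Fil_d$ if and only if $\deg \beta_j \le p^{j+1} d$ for all $j$.
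\end{proof}

\section{The monomial representation}

Let $T$ be the diagonal torus in $\GL_n$ and $N = T \rtimes S_n$ its normalizer. A product of monomial matrices is computed without any additions, so applying the Teichm\"uller map to each entry gives a homomorphism $N(R) \to \GL_n(W_r(R))$. By \eqref{teich}, in characteristic $p$ the filtration of $W_r(R)^n$ by the images of the powers of $V$ has as its quotients the natural module and its first $r-1$ Frobenius twists.

Twisting by the $S_n$-torsor of an \'etale $K$-algebra $E$ turns this into the action of $E^\times$ on $W_r(E)$ in which $y$ acts as multiplication by $[y]$. The sum of the coordinates, which is $S_n$-invariant, turns into the trace. We will study the equation
\begin{equation} \label{eqn}
\Tr [x] = 0 \quad \text{in $W_r(K)$}.
\end{equation}

To write it in coordinates, let $\xi_1, \ldots, \xi_n$ be indeterminates and define symmetric polynomials $w_j, z_m \in \Z[\xi_1, \ldots, \xi_n]$ by
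\[
\sum_{i=1}^n [\xi_i] = (w_0, w_1, \ldots) \quad \text{and} \quad \prod_{i=1}^n (1 - \xi_i X) = \prod_{m \ge 1} (1 - z_m X^m).
\]
Note that $z_m$ is homogeneous of degree $m$. For $x \in E$, we write $w_j(x)$ for the value of $w_j$ at the $n$ images of $x$ in $K_\sep$. The value of $z_m$ at these images is the element $z_m(x)$ of the introduction. Equation \eqref{eqn} says that $w_0(x) = \cdots = w_{r-1}(x) = 0$.

The first two parts of the next lemma are well known from the theory of big Witt vectors, see for example \cite{Haz}.

\begin{lem} \label{dim}
With the notation above:
\begin{enumerate}
\item \label{dim.gen} $z_1, \ldots, z_n$ generate the ring of symmetric polynomials in $\Z[\xi_1, \ldots, \xi_n]$.
\item \label{dim.eq} $w_j = z_{p^j}$ for all $j \ge 0$.
\item \label{dim.dim} If $n > p^{r-1}$, then the subscheme $Z_r$ of $\P^{n-1}_k$ defined by $w_0 = \cdots = w_{r-1} = 0$ has dimension $n - r - 1$.
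\end{enumerate}
\end{lem}

\begin{proof}
Comparing coefficients of $X^m$ shows that the $m$-th elementary symmetric polynomial is $\pm z_m$ plus an integer polynomial in $z_1, \ldots, z_{m-1}$, whence \eqref{dim.gen}.

Taking logarithmic derivatives in the definition of the $z_m$ gives $\sum_i \xi_i^\ell = \sum_{m \mid \ell} m z_m^{\ell/m}$ for every $\ell \ge 1$. Letting $\ell$ run over the powers of $p$, we find that $\sum [\xi_i]$ and $(z_1, z_p, z_{p^2}, \ldots)$ have the same ghost components. As $\Z[\xi_1, \ldots, \xi_n]$ is torsion-free, \eqref{dim.eq} follows.

By \eqref{dim.gen}, the morphism $(z_1, \ldots, z_n) \colon \Aff^n_k \to \Aff^n_k$ is finite and surjective. By \eqref{dim.eq}, the cone over $Z_r$ is the inverse image of a coordinate subspace of codimension $r$, so it has dimension $n-r$.
\end{proof}

\section{Elements of trace zero}

In this section, $K$ is a \emph{perfect} field of characteristic $p$ and $E = K(u)$ is a field extension of degree $n$. Then $E$ is separable over $K$ and is itself perfect. We write $f$ for the minimal polynomial of $u$. Our aim is to solve \eqref{eqn}, and we begin with the first interesting case.

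\begin{eg} \label{two}
Take $r = 2$, so that $w_0 = \sum \xi_i$ and $w_1 = \frac{1}{p} \left( \sum \xi_i^p - (\sum \xi_i)^p \right)$. If $n \ge p+2$, there is a nonzero $y \in E$ such that
\[
\Tr(y^p u^i) = 0 \quad \text{for $0 \le i \le p$},
\]
because these are $p+1$ linear conditions on $y^p$. The cases $i = 0$ and $i = p$ give $\Tr(y) = \Tr(yu) = 0$. For $b, c \in K$, the remaining cases kill the mixed terms in the binomial expansion of $w_1(by + cyu)$, leaving
\[
w_1(by + cyu) = b^p w_1(y) + c^p w_1(yu).
\]
As $K$ is perfect, this vanishes for some $(b, c) \ne (0,0)$, and $x = y(b + cu)$ is a nonzero solution of \eqref{eqn}.
\end{eg}

To iterate this argument we need to solve more equations than just \eqref{eqn}. For $y \in E$ and $r \ge 1$, define a $W(K)$-linear map
\[
\lambda_{y,r} \colon W(K[t]) \to W_r(K) \quad \text{via} \quad \lambda_{y,r}(\alpha) := \Tr\left( [y] \cdot \alpha(u) \right),
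\]
where $\alpha(u) \in W_r(E)$ is obtained by evaluating the first $r$ components of $\alpha$ at $t = u$. For $g \in K[t]$ and $\alpha \in W(K[t])$ we have
\begin{equation} \label{rules}
\lambda_{yg(u), r}(\alpha) = \lambda_{y,r}([g]\alpha) \quad \text{and} \quad \lambda_{y,r+1}(V\alpha) = V\lambda_{y^p, r}(\alpha),
\end{equation}
the second by \eqref{teich}. We say that $y$ is \emph{$(r,d)$-null} if $\lambda_{y,r}$ vanishes on $\Fil_d$. In particular, an $(r,0)$-null element satisfies \eqref{eqn}, because $1 \in \Fil_0$.

\begin{lem} \label{base}
If $y$ is $(r,d)$-null for some $r \ge 1$, then $\Tr(y h(u)) = 0$ for all $h \in P_d$. If $n \ge d+2$, then there is a nonzero $(1,d)$-null element of $E$.
\end{lem}

\begin{proof}
The initial component of $\lambda_{y,r}(\alpha)$ is $\Tr(y \alpha_0(u))$. Taking $\alpha = [h]$ gives the first claim. It also follows that $y$ is $(1,d)$-null as soon as it satisfies the $d+1$ linear equations $\Tr(yu^i) = 0$ for $0 \le i \le d$.
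\end{proof}

The following lemma gains one in the length of the Witt vectors, at the cost of dividing the degree by about $2p$.

\begin{lem} \label{step}
Let $r \ge 1$ and $d \ge 0$, and suppose that $y^p$ is $(r, p(2d+1))$-null. Then there is a nonzero $g \in P_{d+1}$ such that $y g(u)$ is $(r+1, d)$-null.
\end{lem}

\begin{proof}
Put $D := 2d+1$ and $\lambda := \lambda_{y, r+1}$. By the hypothesis and \eqref{rules}, $\lambda$ vanishes on $V\Fil_{pD}$. By Lemma \ref{fil}\eqref{fil.ker}, there is therefore an additive map $\mu \colon P_D \to W_{r+1}(K)$ such that
\[
\lambda(\alpha) = \mu(\alpha_0) \quad \text{for all $\alpha \in \Fil_D$.}
\]
For $c \in K$ and $h \in P_D$, we have $\mu(ch) = \lambda([c][h]) = [c]\mu(h)$.

As $\mu$ is additive and $P_D$ is killed by $p$, we have $p\mu(h) = 0$. By \eqref{timesp}, the first $r$ components of $\mu(h)$ are zero. That is, $\mu(h) = V^r \nu(h)$ for a unique $\nu(h) \in W_1(K) = K$. The map $\nu$ is additive because $V^r$ is additive and injective, and $\nu(ch) = c^{p^r} \nu(h)$ by \eqref{teich}. Since $K$ is perfect,
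\[
\ell(h) := \nu(h)^{1/p^r}
\]
defines a $K$-linear form on $P_D$, whose kernel is the kernel of $\mu$.

Consider now the $d+1$ linear equations
\[
\ell(g t^i) = 0 \quad \text{for $0 \le i \le d$}
\]
in the unknown $g \in P_{d+1}$. (They make sense because $\deg g t^i \le D$.) As $\dim P_{d+1} = d+2$, they have a nonzero solution $g$, and $\mu$ vanishes on $g P_d$. For $\alpha \in \Fil_d$, the product $[g]\alpha$ lies in $\Fil_D$ by Lemma \ref{fil}\eqref{fil.ring}, and its initial component is $g\alpha_0$. Hence
\[
\lambda_{yg(u), r+1}(\alpha) = \lambda([g]\alpha) = \mu(g\alpha_0) = 0. \qedhere
\]
\end{proof}

The equation \eqref{eqn} has the solution $x = 1$ whenever $p^r$ divides $n$, and this solution is of no use in Lemma \ref{free}. The last sentence of the next proposition will allow us to avoid it.

\begin{prop} \label{solve}
If $r \ge 2$ and $n \ge n_r$, then there is a nonzero $x \in E$ such that $\Tr[x] = 0$ in $W_r(K)$. If moreover $\Tr(u) \ne 0$ and the derivative $f'$ has no root in $K$, then $x$ can be chosen outside of $K$.
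\end{prop}

\begin{proof}
Define $d_r := 0$ and $d_j := p(2d_{j+1} + 1)$ for $j = r-1, \ldots, 1$. Then $d_{r-1} = p$ and
\[
d_1 = p \left( 1 + 2p + \cdots + (2p)^{r-2} \right) = n_r - 2.
\]
We construct nonzero $(j, d_j)$-null elements $y_j \in E$ for $j = 1, \ldots, r$. Lemma \ref{base} provides $y_1$. Given $y_j$ with $j < r$, apply Lemma \ref{step} to its $p$-th root. We obtain a nonzero polynomial $g_j$ of degree at most $d_{j+1} + 1$ such that
\[
y_{j+1} := y_j^{1/p} \, g_j(u)
\]
is $(j+1, d_{j+1})$-null. As $\deg g_j \le d_1 < n$, the element $y_{j+1}$ is not zero. Thus $x := y_r$ is nonzero and $(r,0)$-null, proving the first claim.

Suppose that this $x$ belongs to $K$. Put $g := g_{r-1}$, a polynomial of degree at most 1. The element $y_{r-1} = x^p / g(u)^p$ is $(r-1, p)$-null, so Lemma \ref{base} gives
\[
\Tr\left( h(u) / g(u)^p \right) = 0 \quad \text{for all $h \in P_p$.}
\]
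If $g$ is constant, we take $h = t$ and find $\Tr(u) = 0$. Otherwise, $g$ is a scalar multiple of $t - s$ for some $s \in K$. Taking $h = (t-s)^{p-1}$, we find
\[
0 = \Tr\left( \frac{1}{u-s} \right) = -\frac{f'(s)}{f(s)},
\]
so $s$ is a root of $f'$.
\end{proof}

\begin{rmk}
Over a finite field, the Chevalley--Warning theorem gives a nonzero solution of \eqref{eqn} as soon as $n > 1 + p + \cdots + p^{r-1}$. For $r = 2$, this is exactly the condition $n \ge n_2$. We do not know whether it suffices for $r \ge 3$ over an arbitrary field. If it does, and the solution can be taken outside of $K$, then the base $2p$ of the logarithm in Theorem \ref{main} can be replaced by $p$, at the cost of an additive constant.
\end{rmk}

\section{The general polynomial: proof of Theorems \ref{main} and \ref{precise}}

We return to the general polynomial $f = t^n + a_1 t^{n-1} + \cdots + a_n$ and the extension $E_0 = K_0(u_1)$ of $K_0 = k(a_1, \ldots, a_n)$. To apply the previous section we pass to the perfect closure of $K_0$, and afterwards descend by raising to a power of $p$. (It is known that purely inseparable extensions are harmless in this setting, compare \cite[\S3]{Shukla}.)

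\begin{lem} \label{deriv}
If $n \ge 5$, then $f'$ has no root in the perfect closure of $K_0$.
\end{lem}

\begin{proof}
Setting $a_0 := 1$, we have $f' = \sum_{i=1}^n i a_{n-i} t^{i-1}$. At least two of the integers $i = 2, 3, 4, 5$ are prime to $p$, so at least two positive powers of $t$ occur in $f'$ with nonzero coefficient.

As an element of $k[a_1, \ldots, a_n, t]$, the polynomial $f'$ is the sum of $a_{n-1}$ and a polynomial not involving $a_{n-1}$, so it is irreducible. By Gauss's lemma it is irreducible in $K_0[t]$. If it had a root that is purely inseparable over $K_0$, it would be a scalar multiple of $t^{p^e} - b$ for some $e \ge 0$ and $b \in K_0$, contradicting the previous paragraph.
\end{proof}

(For $n = 4$ and $p = 2$, we have $f' = a_1 t^2 + a_3$ and the conclusion fails, in agreement with Example \ref{S4}.)

\begin{prop} \label{generic}
If $r \ge 2$ and $n \ge \max \{ n_r, 5 \}$, then there is an $x \in E_0 \setminus K_0$ such that $w_j(x) = 0$ for $0 \le j < r$.
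\end{prop}

\begin{proof}
Let $K$ be the perfect closure of $K_0$. The polynomial $f$ is separable and irreducible over $K_0$, so it remains irreducible over $K$. Thus $E := K(u_1)$ has degree $n$ over $K$, it is purely inseparable over $E_0$, and its $K$-embeddings are given by $u_1 \mapsto u_i$. We have $\Tr(u_1) = -a_1 \ne 0$, and $f'$ has no root in $K$ by Lemma \ref{deriv}. Proposition \ref{solve} gives an element $\tilde{x} \in E \setminus K$ such that $w_j(\tilde{x}) = 0$ for $0 \le j < r$.

Pick a power $q$ of $p$ such that $x := \tilde{x}^q$ belongs to $E_0$. As $K$ is perfect and does not contain $\tilde{x}$, it does not contain $x$. As $w_j$ has integer coefficients, $w_j(x) = w_j(\tilde{x})^q = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
Take $x$ as in Proposition \ref{generic}. The homogeneous polynomials $w_0, \ldots, w_{r-1}$ defining $Z_r$ vanish at $(x_1, \ldots, x_n)$. From \eqref{nr} we have $n \ge n_r \ge 2 + p(2p)^{r-2} > p^{r-1}$, so Lemmas \ref{free} and \ref{dim}\eqref{dim.dim} give
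\[
\ed_k(S_n) \le \dim Z_r = n - r - 1. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $n < 2p$, the claim is that $\ed_k(S_n) \le n-2$, which follows from the classical bound $n-3$. Otherwise, put $r := 1 + \lfloor \log_{2p} n \rfloor \ge 2$ and $M := (2p)^{r-1}$, so that $4 \le M \le n$. As $p/(2p-1) \le 2/3$, we have
\[
n_r \le 2 + \tfrac{2}{3}(M-1) \le M \le n.
\]
Theorem \ref{precise} gives $\ed_k(S_n) \le n - r - 1 = n - 2 - \lfloor \log_{2p} n \rfloor$.
\end{proof}

\section{\'Etale algebras: proof of Theorem \ref{normal}}

It remains to specialize the transformation found for the general polynomial.

\begin{proof}[Proof of Theorem \ref{normal}]
Take $k = \F_p$ and let $x \in E_0$ be as in Proposition \ref{generic}. By Lemma \ref{free}, the characteristic polynomial $\chi$ of $x$ has distinct roots. We may therefore pick a nonzero $\Delta \in \F_p[a_1, \ldots, a_n]$ such that, for $R := \F_p[a_1, \ldots, a_n][1/\Delta]$, the element $x$ lies in $R[u_1] \cong R[t]/(f)$ and the discriminants of $f$ and $\chi$ are units in $R$.

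Let $E$ be an \'etale algebra of degree $n$ over an infinite field $K$ of characteristic $p$. Evaluating $\Delta$ on the coefficients of the characteristic polynomial defines a polynomial function on the $K$-vector space $E$. This function is not zero, as one sees over an algebraic closure of $K$, where every monic polynomial of degree $n$ occurs as a characteristic polynomial. Since $K$ is infinite, the function is nonzero at some $v \in E$.

We obtain a homomorphism $R \to K$ that sends $f$ to the characteristic polynomial of $v$. That polynomial has nonzero discriminant, so $v$ generates $E$ and $R[u_1] \otimes_R K \cong E$. The characteristic polynomial of the image of $x$ in $E$ is the image of $\chi$. Its discriminant is also nonzero, so the image of $x$ generates $E$. Finally, for $0 \le j < r$, the element $z_{p^j}(x) = w_j(x) = 0$ is given by a universal integer polynomial in the coefficients of $\chi$, by Lemma \ref{dim}. So $z_{p^j}$ vanishes on the image of $x$ as well.
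\end{proof}

The hypothesis that $K$ is infinite cannot be dropped, because the split algebra $\F_p^n$ has no generator when $n > p$.

\end{document}
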